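\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathsf T}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\mathbf e}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Groves with arbitrary periodic conductances]{Grove arctic curves and local statistics for arbitrary periodic conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the arctic curves and the local statistics of random groves for every positive doubly periodic conductance function on the triangular lattice. The edges of a grove form a Pfaffian process whose kernel is a double contour integral on the spectral curve. At distance $\ell$ from the boundary, the grove is described by an explicit ergodic Gibbs measure up to an error $O(\ell^{-1/4})$. The bound is uniform, arctic curve included, and its exponent is optimal. The liquid region is homeomorphic to the interior of the amoeba modulo its central symmetry, and the arctic curve is dual to a winding curve. This removes George's hypothesis of periodicity under a cluster modular transformation, and extends his results from single edges to all local correlations.
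\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The \emph{cube recurrence} is the relation
$$
f_vf_{v+\e_1+\e_2+\e_3}=f_{v+\e_1}f_{v+\e_2+\e_3}+f_{v+\e_2}f_{v+\e_3+\e_1}+f_{v+\e_3}f_{v+\e_1+\e_2}
$$
for a function $f$ on $\Z^3$. Its solutions are Laurent polynomials in the initial data \cite{FZ02}. Carroll and Speyer \cite{CS04} showed that the monomials are indexed by \emph{groves}. For standard initial data, these are spanning forests of a triangle in the triangular lattice with prescribed boundary connections.

Petersen and Speyer \cite{PS05} proved that a large uniform grove is frozen outside the inscribed circle, and Baryshnikov and Pemantle \cite{BP11} found the limiting probability of a single edge inside it. For periodic conductances, Kenyon \cite{K17} constructed a family of ergodic Gibbs measures (EGMs) $\mu_B$, $B\in\R^2$, on spanning forests (see also \cite{Sun16}), and proved a variational principle for limit shapes.

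George \cite{G17} considered periodic conductances that also return to themselves after finitely many rounds of $Y$--$\Delta$ moves. Under this hypothesis he proved that the generating functions of the one-edge probabilities solve a finite linear system \cite[Theorem 4.1]{G17}, and he extracted arctic curves in examples with a $1\times2$ fundamental domain. He expected the macroscopic regions to be governed by the EGMs, and asked whether the dual of the arctic curve is winding in every genus.

In this paper we treat all positive periodic conductances. We assume nothing about the $Y$--$\Delta$ dynamics, and the spectral curve may be singular. Our results are the following.
\begin{itemize}
\item All edge correlations are Pfaffians of an explicit double contour integral (Theorem \ref{exact}).
\item The liquid region, together with the arctic curve, is the image of $\A/\pm$ under an explicit homeomorphism, where $\A$ is the amoeba of the spectral curve. Every solid or gaseous component of $\R^2\setminus\A$ contributes a macroscopic region. The arctic curve is dual to a winding curve (Theorem \ref{phases}).
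\item Our main result (Theorem \ref{main}) says that for edges $e_1,\dots,e_k$ near the point $n\xi$ of a grove of order $n$, at distance $\ell$ from the boundary,
$$
\PP_n(e_1,\dots,e_k)=\mu_{B(\xi)}(e_1,\dots,e_k)+O(\ell^{-1/4})
$$
for an explicit $B(\xi)$, uniformly in $\xi$. The exponent cannot be improved (Proposition \ref{sharp}).
\end{itemize}
As far as we know, the convergence of the joint local statistics is new even for uniform groves.

The strategy of writing a kernel as a double integral on the spectral curve, counting the zeros of an action, and drawing contours on the amoeba comes from the dimer model. It is due to Berggren and Borodin \cite{BB23}, building on the method of \cite{OR03}, and was developed in \cite{BdT24,BoBo26,BBG26}. Those papers concern bipartite dimers and do not cover the three-sided boundary connections of groves. For such connections Kenyon and Wilson \cite{KW08} expressed the partition function through Pfaffians, and Section \ref{pfsec} is a version of their formula adapted to edge correlations. The spectral data of Proposition \ref{bloch} have the form familiar from \cite{DGNS04,Dol06,KO06,Fo15,G19}. We derive them directly, since we need them for singular curves too.

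\section{Groves and Pfaffians}
\subsection{Groves}
Indices $a,b$ run over $\{1,2,3\}$ and are read modulo $3$. We put $\epsilon_{a,a\pm1}=\pm1$ and $\epsilon_{aa}=0$. For $v\in\Z^3$ let $|v|=v_1+v_2+v_3$. The \emph{level} $L_n=\{v:|v|=n\}$ is a triangular lattice with edges $\{v,v+\e_a-\e_b\}$.

For $n\ge2$, let $\T_n$ be the graph obtained from $L_n\cap\Z_{\ge0}^3$ by deleting the three corners and the edges that run along the sides. The $n-1$ vertices of the \emph{side} $S_a=\{v\in\T_n:v_a=0\}$ are called \emph{boundary vertices}. We partition them as follows. For each corner and each $1\le j<n/2$, the two boundary vertices at distance $j$ from that corner form a block. If $n$ is even, the three midpoints of the sides form a block.

A \emph{grove} of order $n$ is a spanning forest of $\T_n$ in which the boundary vertices of each component form one block. Up to the reflection $v\mapsto-v$ and the isolated corners, these are the simplified groves of \cite{CS04,PS05,G17}. Given conductances $c_e>0$, the measure $\PP_n$ gives a grove a probability proportional to the product of the conductances of its edges. We write $\PP_n(e_1,\dots,e_k)$ for the probability that the distinct edges $e_1,\dots,e_k$ are all present.

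The Laplacian of $L_n$ is $\Delta h(v)=\sum_{v'\sim v}c_{vv'}(h(v)-h(v'))$, and $\Delta_n$ is the Laplacian of $\T_n$. Orient each edge $e$ from $e^-$ to $e^+$ and put
$$
\nabla_eh=\sqrt{c_e}\,(h(e^+)-h(e^-)),\qquad \delta_e=\sqrt{c_e}\,(1_{e^+}-1_{e^-}).
$$

\subsection{The $Y$--$\Delta$ transformation}\label{ydsec}
For $b=a+1$, write $c_{ab}(v)$ for the conductance of the edge $\{v+\e_a,v+\e_b\}$. The $Y$--$\Delta$ relation
\begin{equation}\label{yd}
c_{ab}(v+\e_{b+1})=\frac{c_{ab}(v)}{(c_{12}c_{23}+c_{23}c_{31}+c_{31}c_{12})(v)}
\end{equation}
is invertible, so positive conductances on one level extend uniquely to all levels. A function $h$ on $\Z^3$ is \emph{discrete holomorphic} if
\begin{equation}\label{cr}
h(v+\e_a+\e_b)-h(v)=i\,c_{ab}(v)\bigl(h(v+\e_b)-h(v+\e_a)\bigr),\qquad b=a+1 .
\end{equation}
The four points in \eqref{cr} form a \emph{rhombus} of type $ab$.

The rhombi with $|v|=n-1$ tile a plane, in which $L_{n-1}\cup L_{n+1}$ is the set of faces of $L_n$. On these rhombi, \eqref{cr} says that $h$ is harmonic on $L_n$ and that its values on the faces form a harmonic conjugate. Such a solution extends uniquely to $\Z^3$. Indeed, by \eqref{yd} the three equations for $h(v+\e_1+\e_2+\e_3)$ all give the average of $h(v+\e_1),h(v+\e_2),h(v+\e_3)$ with weights $c_{31}c_{12},c_{12}c_{23},c_{23}c_{31}$, and the downward direction is symmetric.

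\subsection{Edge correlations}\label{pfsec}
Let $\mathcal V$ be the space of triples $(\theta^1,\theta^2,\theta^3)$ of complex functions on the vertices of $\T_n$ such that $\theta^a=0$ on $S_a$ and $\theta^1+\theta^2+\theta^3$ is a constant $\tau$, with $\tau=0$ if $n$ is odd. The linear forms $\theta^a_e=\nabla_e\theta^a\in\mathcal V^*$ satisfy $\sum_a\theta_e^a=0$. Hence $\Theta_e=\theta^a_e\wedge\theta^{a+1}_e$ does not depend on $a$. Put $\Theta=\sum_e\Theta_e$, and let $[\,\cdot\,]$ denote the component of top degree in $\bigwedge\mathcal V^*$.

\begin{proposition}\label{pf}
We have $[\exp\Theta]\ne0$. If $M_{ab}(e,f)=[\theta^a_e\wedge\theta^b_f\wedge\exp\Theta]/[\exp\Theta]$, then for any $a\neq b$,
$$
\PP_n(e_1,\dots,e_k)=\epsilon_{ab}^k\Pf\begin{pmatrix}M_{aa}(e_i,e_j)&M_{ab}(e_i,e_j)\\ M_{ba}(e_i,e_j)&M_{bb}(e_i,e_j)\end{pmatrix}_{i,j=1}^k .
$$
\end{proposition}

\begin{proof}
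Let $\varepsilon=1$ for even $n$ and $\varepsilon=0$ for odd $n$. If $\T_n$ has $V$ vertices, then $\dim\mathcal V=2V-3(n-1)+\varepsilon$. The form $[\exp\Theta]$ is the sum of $\bigwedge_{e\in H}\Theta_e$ over sets $H$ of $\frac12\dim\mathcal V$ edges. A term is nonzero exactly when no nonzero $\theta\in\mathcal V$ is constant on each component of $H$.

If a term is nonzero, then $H$ has no cycle, so it has $(3(n-1)-\varepsilon)/2$ components. Each component meets at least two sides, since otherwise it carries a nonzero constant $\theta$ with $\tau=0$. For even $n$ some component meets all three sides, since otherwise there is a $\theta$ with $\tau=1$. By counting, each component has exactly two boundary vertices, except for one with three when $n$ is even. By planarity the pairs are nested around the corners, so $H$ is a grove. Conversely, on a grove the only such $\theta$ is zero.

Now let $H$ be a grove. The product of the forms $\Theta_e/c_e$ over a tree depends only on the vertex set of the tree, because the edge vectors of two trees on the same set are related by a matrix of determinant $\pm1$. We may therefore replace each component by a star centred at a boundary vertex. The edges between boundary vertices then give a form of top degree in the boundary values of $\theta$, which is the same for all groves. In its presence, the remaining edges contribute $\bigwedge_v\theta^1(v)\wedge\theta^2(v)$ over the interior vertices.

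Thus $\bigwedge_{e\in H}\Theta_e$ is $\prod_{e\in H}c_e$ times a fixed nonzero form, and
$$\PP_n(e_1,\dots,e_k)=[\Theta_{e_1}\wedge\dots\wedge\Theta_{e_k}\wedge\exp\Theta]/[\exp\Theta].$$
Since $\Theta_e=\epsilon_{ab}\theta_e^a\wedge\theta_e^b$, Wick's formula gives the Pfaffian.
\end{proof}

The kernel $M$ is determined by a boundary value problem.

\begin{lemma}\label{bvp}
Fix $b$ and an edge $f$ of $\T_n$. Suppose that $h^1,h^2,h^3:L_n\to\C$ satisfy:
\begin{enumerate}
\item $\Delta h^a=\epsilon_{ab}\delta_f$, and $h^a(v)=0$ whenever $v_a\le0$;
\item $h^1+h^2+h^3$ is constant on $\T_n$, and vanishes there if $n$ is odd;
\item $\sum_{v\in S_{b-1}}\Delta_nh^b(v)=0$ if $n$ is even.
\end{enumerate}
Then $M_{ab}(e,f)=\nabla_eh^a$ for all $a$ and $e$.
\end{lemma}

\begin{proof}
The triple $h$ restricts to an element of $\mathcal V$. The functions $J^a=\Delta_nh^a-\epsilon_{ab}\delta_f$ sum to zero, and $J^a$ vanishes at interior vertices and on $S_a$. Summation by parts gives
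$$
\iota_h\Theta-\theta_f^b=\sum_v\bigl(J^b(v)\theta^{b+1}(v)-J^{b+1}(v)\theta^b(v)\bigr).
$$
Only $S_{b-1}$ contributes. There $J^{b+1}=-J^b$, so the sum is $\tau\sum_{S_{b-1}}J^b=0$. Hence
$$\iota_h(\theta_e^a\wedge\exp\Theta)=(\nabla_eh^a-\theta_e^a\wedge\theta^b_f)\wedge\exp\Theta .$$
The left side has no component of top degree, which proves the lemma.
\end{proof}

\section{The spectral curve of a periodic network}
\subsection{The Laplacian on a torus}\label{torus}
From now on the conductances are invariant under $mL_0$ for some $m\ge1$. Every sublattice of finite index in $L_0$ contains such a lattice, so this covers all doubly periodic conductances.

A function has \emph{multipliers} $(z,w)$ if the translations by $m(\e_2-\e_3)$ and $m(\e_1-\e_3)$ multiply it by $z$ and $w$. On such functions $\Delta$ acts as an $m^2\times m^2$ matrix. Let $P(z,w)$ be its determinant and $Q$ its adjugate. We index $Q$ by $v,v'\in L_n$, so that $v\mapsto Q_{vv'}/P$ has multipliers $(z,w)$ and has Laplacian $1$ at $v'$ and $0$ off the translates of $v'$. Then $P(z^{-1},w^{-1})=P(z,w)$ and $Q_{vv'}(z^{-1},w^{-1})=Q_{v'v}(z,w)$.

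After conjugation by $w^{v_1/m}$, every entry of $\Delta$ has degree at most $1/m$ in $w$. Therefore $\deg_wP\le m$ and
\begin{equation}\label{deg}
\deg_wQ_{vv'}<m\qquad\text{if }v_1\le v_1' .
\end{equation}
The coefficient of $w^m$ in $P$ is a monomial times a product of $m$ linear binomials in $z$, one for each row of the torus. By symmetry, the Newton polygon of $P$ is a hexagon with sides of length $m$.

Let $\Sigma$ be the compact normalization of the \emph{spectral curve} $\{P=0\}$, let $g$ be its genus, and let $\Sigma^\circ$ be the part over $(\C^*)^2$. The \emph{amoeba} $\A$ is the image of $\Sigma^\circ$ under $\Log=(\log|z|,\log|w|)$. The \emph{Ronkin function} $R(B)$ is the average of $\log|P|$ over the torus $\{\Log=B\}$.

Kenyon \cite[Theorem 1.4]{K17} proved that the spectral curve is a simple Harnack curve, possibly singular. We use the following standard properties of such curves \cite{M00,MR01,KO06,KOS06,KO07}.
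\begin{itemize}
\item[(H1)] $P$ is irreducible, and its singular points in $(\C^*)^2$ are isolated real nodes.
\item[(H2)] The real locus of $\Sigma$ consists of ovals $O_0,\dots,O_g$, which cut $\Sigma$ into two open planar halves $\Sigma^\pm$. The points at infinity lie on $O_0$, in the cyclic order of the sides of the Newton polygon.
\item[(H3)] $\Log$ maps the closure of either half in $\Sigma^\circ$ homeomorphically onto $\A$. The components of $\R^2\setminus\A$ are convex.
\item[(H4)] $R$ is convex, and strictly convex in the interior of $\A$. On $\Sigma^+$ the map $(\arg z,\arg w)$ is single-valued and agrees with $\nabla R\circ\Log$ up to an invertible affine map.
\end{itemize}

The involution $\sigma(z,w)=(z^{-1},w^{-1})$ acts on $\A$ as $B\mapsto-B$. This map preserves orientation, so $\sigma$ preserves each half. The point $(1,1)$ is a node, and its preimages $o_\pm\in\Sigma^\pm$ are fixed by $\sigma$. Since $0\in\A$, no component $E$ of $\R^2\setminus\A$ equals $-E$. We identify $\partial E$ with an oval $O_j$, $j\ge1$, or with an arc of $O_0$.

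Let $A_1$ be the set of points at infinity where $w=\infty$ and $z\in\C^*$. Define $A_2,A_3$ by cyclically permuting the coordinates of $\Z^3$. Each point at infinity gives a tentacle of $\A$, and tentacles in the same family are parallel. We orient the plane so that the six families appear clockwise in the order
\begin{equation}\label{order}
A_1,\ \sigma A_3,\ A_2,\ \sigma A_1,\ A_3,\ \sigma A_2 .
\end{equation}
For $a\ne b$, the \emph{corner} $E_{ab}$ is the component of $\R^2\setminus\A$ between $A_a$ and $\sigma A_b$.

\subsection{Ergodic Gibbs measures}
For $B\in\R^2$ put
$$
G_B(v,f)=\frac1{(2\pi i)^2}\iint_{\Log=B}\frac{\sum_{v'}Q_{vv'}\delta_f(v')}{P}\,\frac{dz}z\frac{dw}w,\qquad K_B(e,f)=\nabla_eG_B(\cdot,f).
$$
Then $\Delta G_B(\cdot,f)=\delta_f$ and $K_{-B}(e,f)=K_B(f,e)$.

The EGM of slope $\pm\nabla R(B)$ is the probability measure $\mu_B=\mu_{-B}$ on spanning forests of $L_n$ given by
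$$\mu_B(e_1,\dots,e_k)=\det\bigl(K_B(e_i,e_j)\bigr)_{i,j=1}^k;$$
see \cite[Theorem 1.3]{K17}. It is \emph{liquid} for $B$ in the interior of $\A$, \emph{gaseous} for $B$ in a bounded component of the complement, and \emph{solid} for $B$ in an unbounded one. The measure $\mu_0$ is the spanning tree measure.

\subsection{The Bloch function}
\begin{proposition}\label{bloch}
After multiplying the conductances on $L_n$ by a positive constant and labelling the halves suitably, there are meromorphic functions $\psi_v$, $v\in\Z^3$, on $\Sigma$ with the following properties. The function $v\mapsto\psi_v$ is discrete holomorphic with multipliers $(z,w)$, it has $\psi_0=1$, and:
\begin{enumerate}
\item There are $m$-periodic sequences $(\alpha_s^a)_{s\in\Z}$ running through $A_a$, and divisors $D_v$ consisting of one point on each of $O_1,\dots,O_g$, such that
$$
\dv\psi_v=\mathbf d(v)+D_v-D_0,\qquad \mathbf d(v)=\sum_a\sum_{s=1}^{v_a}(\sigma\alpha^a_s-\alpha^a_s).
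$$
Here $\sum_{s=1}^{j}$ means $-\sum_{s=j+1}^0$ if $j<0$.
\item $\psi_v(o_+)=1$ and $\psi_v(o_-)=(-1)^{|v|}$.
\item There is a differential $\omega$ with divisor $D_0+\sigma D_0-o_+-o_-$ such that
$$
\frac{Q_{vv'}\,dz}{zw\,\partial_wP}=\psi_v\,(\psi_{v'}\circ\sigma)\,\omega\qquad(v,v'\in L_n).
$$
\end{enumerate}
Moreover, all levels have the same spectral curve.
\end{proposition}

\begin{proof}
A harmonic function with multipliers $(z,w)\ne(1,1)$ has a unique conjugate with the same multipliers. So by Section \ref{ydsec}, restriction to any level identifies the discrete holomorphic functions with these multipliers with the kernel of the Laplacian. This proves the last assertion. At smooth points of the curve $Q\neq0$, so the kernel is a line. This defines $\psi$ up to a common factor.

\smallskip\noindent\emph{Step 1: orders at infinity.}
In terms of $\phi_v=i^{-v_1+v_2-v_3}h(v)$, the equations \eqref{cr} read
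\begin{align*}
\phi_{v+\e_1+\e_2}&=c_{12}\phi_{v+\e_1}+\phi_v+c_{12}\phi_{v+\e_2},\\
c_{31}\phi_{v+\e_1}&=\phi_{v+\e_1+\e_3}+\phi_v+c_{31}\phi_{v+\e_3},\\
\phi_v&=\phi_{v+\e_2+\e_3}+c_{23}(\phi_{v+\e_2}+\phi_{v+\e_3}).
\end{align*}
The first multiplier of $\phi$ is $t=(-1)^mz$. Fix a level $k$. Let $\mathbf x_s,\mathbf y_s\in\C^{2m}$ list the values of $\phi$ on one period of the paths
$$\{v_1=s,\ |v|\in\{k-1,k\}\}\qquad\text{and}\qquad\{v_1=s,\ |v|\in\{k,k+1\}\}.$$
The first two equations express each value on the path of $\mathbf y_s$ as a positive combination of the preceding value and two consecutive values on the path of $\mathbf x_{s-1}$. Going once around the period gives
$$(t-t_s)\mathbf y_s=N_s(t)\mathbf x_{s-1}.$$
Here $t_s>0$ is the product of the $c_{12}$ divided by the product of the $c_{31}$ met on the way, and the entries of $N_s$ are Laurent polynomials that are positive for $t>0$. The third equation expresses $\mathbf x_s$ positively through $\mathbf y_s$.

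Thus $\mathbf x_m=\prod_{s=1}^m(t-t_s)^{-1}N(t)\mathbf x_0$, with $N(t)$ positive for $t>0$. Identify the paths of $\mathbf x_0$ and $\mathbf x_m$ by translation. The Perron eigenvalue $\lambda(t)$ of $N(t)$ and its positive eigenvector are analytic in $t$. They give a branch
$$w=\lambda(t)\Big/\prod_{s=1}^m(t-t_s)$$
of the curve, with local coordinate $t$. Let $\alpha_s^1\in A_1$ be the point $t=t_s$ of this branch. The poles of $w$ at these points have total order $m$, which is the length of the side of the Newton polygon. So these points exhaust $A_1$, and near each of them the curve is a smooth graph over $z$ in the coordinates $(z,1/w)$.

On this branch, for $||v|-k|\le1$, the value $\phi_v$ is $\prod_{s=1}^{v_1}(t-t_s)^{-1}$ times a positive analytic function. Since $k$ is arbitrary, no $\psi_v$ vanishes identically. Normalizing $\psi_0=1$, we find that $\dv\psi_v$ agrees with $\mathbf d(v)$ on $A_1$.

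The reflection $v\mapsto-v$ preserves the form of \eqref{cr} and the number $t_s$ attached to each strip of rhombi, and it inverts the multipliers. So the same conclusion holds on $\sigma A_1$, and by cyclic symmetry at all points at infinity.

Let $D_0$ be the least divisor on $\Sigma^\circ$ that bounds the poles of all the $\psi_v$. It is finite, because on $\Sigma^\circ$ every $\psi_v$ is a combination, with holomorphic coefficients, of a fixed finite set of them. Then $\dv\psi_v=\mathbf d(v)+D_v-D_0$, where the $D_v$ are effective, have equal degrees, and have no common point.

\smallskip\noindent\emph{Step 2: for adjacent $x,y\in\Z^3$, the real part of $\psi_y/\psi_x$ is positive on one half of $\Sigma$ and negative on the other.}
The argument is in the spirit of the proof of maximality in \cite{KOS06}. By Step 1, the ratio of the values of $\psi$ at two vertices of a rhombus is nonconstant. Fix a level $k$, and take a generic $p\in\Sigma^\circ$, so that on the rhombi around $L_k$ none of these ratios is real, imaginary or infinite.

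For an angle $\vartheta$, put $h=\re(e^{i\vartheta}\psi(p))$ on $L_k$ and $h=\im(e^{i\vartheta}\psi(p))$ on $L_{k\pm1}$. Then $h$ satisfies \eqref{cr} without the factor $i$. For a rhombus of type $ab$, let $\chi$ be the number of sign changes of $h$ on its sides parallel to $\e_a$, minus the number on its sides parallel to $\e_b$. This number is even. The value $\chi=2$ would give the two members of the equation opposite signs, so $\chi\le0$.

Averaged over $\vartheta$, the number of sign changes on a side is periodic. Each side is counted positively in one of its two rhombi and negatively in the other. Summing over the torus, we conclude that $\chi=0$ for every rhombus and almost every $\vartheta$.

As $\vartheta$ passes a zero of $h(x)$, the number $\chi$ does not change. So the two neighbours $y,y'$ of $x$ in a rhombus have the same sign at that moment. This says that $\re(\psi_y/\psi_x)$ and $\re(\psi_{y'}/\psi_x)$ have the same sign. Hence the sign is the same for all adjacent pairs.

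By the open mapping theorem, the set $Z=\{\psi_y/\psi_x\in i\R\cup\{\infty\}\}$ consists of the points near which both signs occur. It is therefore independent of the pair, and it has no isolated points. Both $z$ and $w$ are products of an even number of such ratios, so they are real on $Z$. By (H1), $Z$ lies in the real locus. Finally, conjugating \eqref{cr} gives $\psi_v(\bar p)=(-1)^{|v|}\overline{\psi_v(p)}$, which proves the claim. We let $\Sigma^+$ be the half with the positive sign.

It follows that $\psi_y/\psi_x$ has no zeros or poles in $\Sigma^\pm$, and that it maps each oval as a covering onto $i\R\cup\{\infty\}$. So every $D_y$ meets each of $O_1,\dots,O_g$.

\smallskip\noindent\emph{Step 3: the differential.}
On $\Sigma$ the columns of $Q$ are proportional to $\psi$ and its rows to $\psi\circ\sigma$. This defines $\omega\ne0$. Call $\omega_{vv'}$ the differential in (3).

It is holomorphic over smooth points of the curve, and has at most simple poles over nodes. If $p,\bar p$ lie over a node other than $(1,1)$, then $\psi(p)$ and $\psi(\bar p)$ are independent by Step 2. So $Q$ vanishes at that node and there is no pole. Away from $o_\pm$ the divisors $D_v$, $v\in L_n$, have no common point, because restriction to $L_n$ is injective. At infinity, $\omega_{vv}$ is holomorphic by \eqref{deg} and the smoothness found in Step 1, while $\mathbf d(v)+\sigma\mathbf d(v)=0$. Together these facts give
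$$\dv\omega\ge D_0+\sigma D_0-o_+-o_- .$$
Hence $\deg D_0\le g$. By Step 2 equality holds, which proves (1) and (3).

The functions $\psi(o_\pm)$ are periodic and harmonic, hence constant, on each level. By \eqref{cr} they equal $1$ on even levels and some $\kappa_\pm$ on odd levels. Step 2 gives $\re\kappa_+>0$ and $\kappa_-=-\bar\kappa_+$. The residue theorem for $\psi_v(\psi_v\circ\sigma)\omega$ gives $\kappa_+^2=\kappa_-^2$. So $\kappa_+=-\kappa_->0$. Dividing $\psi$ by $\kappa_+$ on odd levels multiplies the conductances on each level by $\kappa_+^{\pm1}$, and gives (2).
\end{proof}

The rescaling changes neither $\PP_n$ nor $K_B$, and we assume from now on that it has been made.

\subsection{Green's functions}
Put $\psi_e=\nabla_e\psi$ and $\eta_f=(\psi_f\circ\sigma)\,\omega$. Since $\psi_f(o_\pm)=0$, the differential $\eta_f$ is holomorphic on $\Sigma^\circ$ and vanishes on $D_0$. So $\psi_v\eta_f$ is holomorphic on $\Sigma^\circ$.

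For a path $\gamma$ in $\R^2$, let $\hat\gamma=\Log^{-1}\gamma\subset\Sigma$. We orient it like $\gamma$ on the half where $\Log$ preserves orientation, and oppositely on the other half. Then $\widehat{\partial X}=\partial\Log^{-1}X$ for a region $X$.

\begin{lemma}\label{green}
After changing the sign of $\omega$ if necessary, the following hold.
\begin{enumerate}
\item If $\gamma$ runs from $B'$ to $B$, then $G_B(v,f)-G_{B'}(v,f)=\frac1{2\pi i}\int_{\hat\gamma}\psi_v\eta_f$.
\item Let $B$ lie in a component of $\R^2\setminus\A$ adjacent to a tentacle of $A_a$. Then $G_B(v,f)=0$ if $v_a\le\min(f^+_a,f_a^-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The lift of a loop bounds in $\Sigma^\circ$, so we may assume that $\gamma$ is a segment parallel to an axis. Suppose that $|z|$ is constant on it and $|w|$ increases. The residue theorem in $w$ gives the formula with $\Log^{-1}\gamma$ oriented by increasing $\arg z$. This orientation leaves larger values of $|z|$ on the right, as $\gamma$ does in the standard orientation of the plane. Exchanging $z$ and $w$ reverses both that orientation and the sign of the differential. So the formula holds up to one global sign.

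(2) Say $a=1$. The component contains the ray from $B$ on which $|w|\to\infty$ with $|z|$ fixed. By \eqref{deg}, the integral in $w$ vanishes.
\end{proof}

In particular $K_B$ is continuous in $B$. Also $G_B$ and $K_B$ are constant on the closure of each component $E$, and we denote their values there by $G_E$ and $K_E$. Writing $\Res_A$ for the sum of the residues on a set $A$, the order \eqref{order} gives
\begin{equation}\label{jump}
G_{E_{b-1,b}}(v,f)-G_{E_{b+1,b}}(v,f)=\Res_{\sigma A_b}\psi_v\eta_f .
\end{equation}

\section{Edge probabilities as contour integrals}
\subsection{The exact formula}
A nonzero real holomorphic differential has an even number of zeros on each oval and $2g-2$ zeros in all, so it cannot vanish on $D_0$. Since $D_0$ is real, the same holds for every nonzero holomorphic differential.

Hence there is a unique differential $\Omega(p,q)$ in $p$ that vanishes on $D_0$ and whose only poles are simple poles at $q,o_+,o_-$ with residues $1,-\frac12,-\frac12$. It is obtained from any differential with these poles by subtracting a holomorphic one. This shows that it is meromorphic in $q$, with at most simple poles at $p$ and on $D_0$, and that it depends continuously on $D_0$. Put
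$$W_{ef}(p,q)=\psi_e(p)\,\Omega(p,q)\,\eta_f(q).$$
On $\Sigma^\circ\times\Sigma^\circ$, its only singularity is a simple pole on the diagonal.

\begin{theorem}\label{exact}
For all edges $e,f$ of $\T_n$ and all $a,b$,
$$
M_{ab}(e,f)=\epsilon_{ab}K_{E_{ab}}(e,f)+\frac1{(2\pi i)^2}\oint_{A_a}\oint_{\sigma A_b}W_{ef}(p,q).
$$
Here $p$ and $q$ run over small positively oriented circles around the points of $A_a$ and $\sigma A_b$ respectively, and the first term is zero if $a=b$.
\end{theorem}

\begin{proof}
Let $\Xi_b(p)=\Res_{q\in\sigma A_b}\Omega(p,q)\eta_f(q)$. This differential vanishes on $D_0$ and has the same principal parts as $\eta_f$ on $\sigma A_b$. Its only other poles are at most simple poles at $o_\pm$, with a common residue $\beta$.

The function $I_a(v)=\Res_{A_a}\psi_v\Xi_b$ is discrete holomorphic on $\Z^3$ and vanishes for $v_a\le0$. If $v\in\Z_{\ge0}^3$, then $\psi_v$ has no poles on $\sigma A_1\cup\sigma A_2\cup\sigma A_3$, and the residue theorem gives
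\begin{equation}\label{sum}
I_1(v)+I_2(v)+I_3(v)=-\Res_{\sigma A_b}\psi_v\eta_f-\beta\,(1+(-1)^{|v|}).
\end{equation}

We apply Lemma \ref{bvp} to $h^a=\epsilon_{ab}G_{E_{ab}}(\cdot,f)+I_a$. Condition (1) follows from Lemma \ref{green}(2). Condition (2) follows from \eqref{jump} and \eqref{sum}.

For (3), let $n$ be even and note that $h^b=I_b$. For $v\in S_{b-1}$, the equations \eqref{cr} for the two edges of $\T_n$ at $v$ give
$$i\Delta_nI_b(v)=I_b(v-\e_{b+1})-I_b(v-\e_b).$$
The sum over $S_{b-1}$ telescopes to $I_b((n-1)\e_b)-I_b((n-1)\e_{b+1})$. The second term is zero. The first equals the left side of \eqref{sum} at $v=(n-1)\e_b$. There the residue vanishes because $f_b^\pm\le n-1$, and the last term vanishes because $n-1$ is odd.
\end{proof}

\subsection{Uniform bounds}
Fix $r>0$. The constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $r$ and on the spectral curve.

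Choose a smooth conformal metric on $\Sigma$ that is invariant under $\sigma$ and conjugation, with distance $d_0$ and norm $|\cdot|_0$. Let $\rho(p)$ be the distance from $p$ to the set of points at infinity. Dividing the length element by $\rho$ gives a metric on $\Sigma^\circ$ with cylindrical ends. We write $d$ for its distance and $\bar d=\min(1,d)$. Lengths, and norms without a subscript, refer to this second metric. We have
\begin{equation}\label{metric}
\rho(p)\,\bar d(p,q)\lesssim d_0(p,q),\qquad\text{and}\qquad d_0(p,q)\lesssim\rho(p)\,d(p,q)\ \text{ if }d(p,q)\le1 .
\end{equation}

For $\alpha\in A_a$, let $u_\alpha$ be the harmonic function on $\Sigma\setminus\{\alpha,\sigma\alpha\}$ that vanishes at $o_+$ and differs from $\log d_0(\cdot,\sigma\alpha)-\log d_0(\cdot,\alpha)$ by a bounded function. It is invariant under conjugation, odd under $\sigma$, and Lipschitz for $d$. Put
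$$
U_v=\sum_a\sum_{s=1}^{v_a}u_{\alpha_s^a},\qquad U_e=\tfrac12(U_{e^+}+U_{e^-}).
$$

\begin{lemma}\label{bounds}
For edges $e,f$ at distance at most $2r$ and $p,q\in\Sigma^\circ$,
$$
|W_{ef}(p,q)|\lesssim\frac{\exp(U_e(p)-U_f(q))}{\bar d(p,q)},\qquad |K_{\Log p}(e,f)|\lesssim\exp(U_e(p)-U_f(p)).
$$
\end{lemma}

\begin{proof}
Consider a meromorphic section of a fixed Hermitian line bundle on $\Sigma$, with boundedly many zeros and poles. Expressing its logarithm through the Green's function of $\Sigma$ shows the following: up to a scalar, its norm is uniformly comparable to the product of the distances to its zeros divided by the product of the distances to its poles. With $\Pi_v(p)=\prod_{x\in D_v}d_0(p,x)$, Proposition \ref{bloch} therefore gives
\begin{equation}\label{two}
|\psi_v|\asymp \exp(U_v)\,\Pi_v/\Pi_0,\qquad |\omega|_0\asymp\lambda\,\Pi_0\cdot(\Pi_0\circ\sigma)/d_0(\cdot,o),
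\end{equation}
for some $\lambda>0$, where $o=\{o_+,o_-\}$.

At the point $\alpha=\alpha^a_{v_a+1}$, equation \eqref{cr} reduces to $\psi_{v+\e_a+\e_b}/\psi_{v+\e_a}=-ic_{ab}(v)$. So all conductances are $\asymp1$. For $e=\{v+\e_a,v+\e_b\}$, the residue of $\psi_e\eta_e$ at $\alpha$ has modulus $\asymp\lambda$. By Lemma \ref{green} it is a difference of two probabilities $\mu_B(e)$. Hence $\lambda\lesssim1$.

The functions $U_{e^\pm}-U_e$ are at most $\frac12\log(1/\rho)+O(1)$. So \eqref{two}, together with the Schwarz lemma for $\psi_{e^+}/\psi_{e^-}-1$ near $o_\pm$, gives the first of the bounds
$$
|\psi_e(p)|\lesssim\frac{\exp(U_e(p))\,d_0(p,o)}{\rho(p)^{1/2}\,\Pi_0(p)},\qquad
|\Omega(p,q)|_0\lesssim\frac{\Pi_0(p)}{\Pi_0(q)\,d_0(p,q)\,d_0(p,o)} .
$$
The second follows from the zeros and poles of $\Omega$. It is uniform because $D_0$ ranges over the compact set $O_1\times\dots\times O_g$. Multiplying these bounds gives
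$$|W_{ef}(p,q)|\lesssim\exp(U_e(p)-U_f(q))\sqrt{\rho(p)\rho(q)}\big/d_0(p,q),$$
and \eqref{metric} yields the first claim. They also give $|\psi_e\eta_f|\lesssim\exp(U_e-U_f)$.

The second claim is clear for $e=f$, so let $e\ne f$. Write $e<_af$ if the midpoint of $e$ has smaller $a$-th coordinate than the midpoint of $f$. In that case Lemma \ref{green}(2) gives $K_E(e,f)=0$ for all $E$ adjacent to $A_a$. This happens for at least one $a$. So by Lemma \ref{green}(1), $K_B(e,f)$ is bounded on compact sets and on $\R^2\setminus\A$. This proves the claim for $p$ in a compact set.

If $p$ is near a point of $A_a$, a path of bounded length across the tentacle gives
$$K_{\Log p}(e,f)=K_E(e,f)+O\bigl(\exp(U_e(p)-U_f(p))\bigr)$$
with $E$ adjacent to $A_a$. Either $e<_af$ and the first term vanishes, or $U_e-U_f$ is bounded below on the tentacle. The tentacles of $\sigma A_a$ follow from $K_{-B}(e,f)=K_B(f,e)$.
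\end{proof}

\section{Arctic curves and local statistics}
\subsection{The phase diagram}
Let $u_a=U_{m\e_a}/m$ and $dF_a=2\partial u_a$. This is the meromorphic differential with imaginary periods whose poles are simple, with residue divisor $\frac1m\sum_{s=1}^m(\sigma\alpha^a_s-\alpha_s^a)$. It depends only on the spectral curve.

Along the real locus $dF_a$ equals $du_a$. So it has a single-valued primitive $F_a$ on $\Sigma^+$ with $F_a(o_+)=0$. Comparing divisors gives
\begin{equation}\label{logs}
m(F_2-F_3)=\log z,\qquad m(F_1-F_3)=\log w .
\end{equation}
For $\xi\in\R^3$ put $F_\xi=\sum_a\xi_aF_a$. Let $\T=\{\xi\in\R_{>0}^3:\xi_1+\xi_2+\xi_3=1\}$ be the rescaled triangle, and let $N$ be the number of points at infinity.

\begin{lemma}\label{zeros}
If $\xi\ne0$ and the coordinates of $\xi$ are neither all positive nor all negative, then the zeros of $dF_\xi$ are real and simple.

If $\xi\in\T$, then $dF_\xi$ has two sign changes on each of $O_1,\dots,O_g$, and one on each arc of $O_0$ that does not bound a corner. It has exactly four further zeros, and one of the following holds.
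\begin{itemize}
\item[(L)] They are $\zeta,\sigma\zeta,\bar\zeta,\sigma\bar\zeta$ for some $\zeta\in\Sigma^+$.
\item[(E)] Two lie on $\partial E$ and two on $\partial(-E)$, for some component $E$ of $\R^2\setminus\A$.
\end{itemize}
No zero has order more than three, and at most one pair $\{p,\sigma p\}$ of real zeros is multiple.
\end{lemma}

\begin{proof}
If $dF_\xi$ has $N'$ poles, then it has $2g-2+N'$ zeros. It changes sign at least twice on each $O_j$, $j\ge1$, where its integral vanishes. It also changes sign between consecutive poles whose residues have the same sign.

By \eqref{order}, in the first case the residues change sign exactly twice around $O_0$, so all zeros are accounted for. For $\xi\in\T$ they change sign six times, which leaves four zeros. By parity, an even number of these lie on each $\partial E$. They are invariant under $\sigma$ and conjugation, and the order at $o_\pm$ is even because $F_\xi$ is odd. This gives the dichotomy.

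The last statement holds because an arc carries at most three zeros, while an oval carries at most four and has two sign changes.
\end{proof}

For $p\in\Sigma^\circ$, consider the condition on $\xi\in\R^3$ that $dF_\xi$ vanish on the divisor $p+\bar p$. It consists of two real linear equations. By Lemma \ref{zeros}, every nonzero solution is a multiple of a point of $\T$. So the solutions form a line, which meets $\T$ in one point $\Phi(p)$.

Explicitly, write $(dF_1,dF_2,dF_3)=\mathbf f\,dx$ in a local coordinate. Then $\Phi(p)$ is proportional to the vector product $\re\mathbf f\times\im\mathbf f$ if $p$ is not real, and to $\mathbf f\times\mathbf f'$ if $p$ is real. By (H3) we may regard $\Phi$ as a map on $\A/\pm$.

We call $\Phi(\operatorname{int}\A)$ the \emph{liquid region} and $\Phi(\partial\A)$ the \emph{arctic curve}. Let $\T_E=\T_{-E}$ be the set of $\xi\in\T$ for which (E) holds with the component $E$ and all zeros are simple.

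Following \cite{KO07}, a real plane curve of degree $k$ is \emph{winding} if two conditions hold. Every real line meets it in at least $k-2$ real points, counted with multiplicity. Moreover, all real lines through some point off the curve, called a centre, meet it in $k$ real points.

\begin{theorem}\label{phases}
For every positive periodic conductance function:
\begin{enumerate}
\item $\Phi$ is a homeomorphism from $\A/\pm$ onto a relatively closed subset of $\T$. The liquid region is open, and its boundary in $\T$ is the arctic curve.
\item The rest of $\T$ is the disjoint union of the sets $\T_E$ over the pairs $\pm E$. Each of these sets is open and nonempty.
\item The map $[dF_1:dF_2:dF_3]$ sends $\Sigma/\sigma$ birationally onto a winding curve of degree $g-1+N/2$ with centre $[1:1:1]$. The arctic curve is dual to the image of the real locus of $\Sigma^\circ$.
\end{enumerate}
\end{theorem}

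\begin{proof}
In a real local coordinate $x$, the equations for $\Phi$ are $\re(\xi\cdot\mathbf f)=0$ and $\im(\xi\cdot\mathbf f)/\im x=0$. They extend continuously to real $x$ and always have rank two, so $\Phi$ is continuous. It is injective on $\A/\pm$ by Lemma \ref{zeros}. Its image is the set of $\xi$ for which $dF_\xi$ has a nonreal or a multiple zero. The continuity of the zeros in $\xi$ now gives (1), and all of (2) except nonemptiness.

The $dF_a$ are linearly independent, so their Wronskian has finitely many zeros. For any other $p\in\partial E$, the zero of $dF_{\Phi(p)}$ at $p$ is exactly double. If $p'\in\partial E\setminus\{p\}$ is close to $p$, there is a $\xi$ close to $\Phi(p)$ with zeros at $p$ and $p'$, and this $\xi$ lies in $\T_E$. Thus $\Phi(\partial E)$ lies in the closure of $\T_E$, which proves (2).

For (3), view the $dF_a$ as sections of the canonical bundle twisted by the $N$ points at infinity. They have no common zero, because the equations above have rank two and each point at infinity is a pole of one of them. The map is invariant under $\sigma$. If $\zeta$ is not real, then neither is its image, and by (L) the fibre through $\zeta$ is $\{\zeta,\sigma\zeta\}$. This gives birationality and the degree.

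The line with coordinates $\xi$ cuts out the zeros of this section. By Lemma \ref{zeros}, at most two of its intersections with the curve are not real, and none is if $\xi_1+\xi_2+\xi_3=0$. The image of $p\in\Sigma^\circ$ lies on the line $\Phi(p)$, which misses $[1:1:1]$, and the points at infinity go to the coordinate points. So $[1:1:1]$ is a centre. Finally, for real $p$ the line $\Phi(p)$ is the tangent at $p$.
\end{proof}

For $\xi\in\T$, let $B(\xi)=\Log\zeta$ in case (L), and let $B(\xi)$ be any point of $E$ in case (E). By Lemma \ref{green} and the continuity of the zeros, $\mu_{B(\xi)}$ is well defined and its correlations are continuous in $\xi$.

\begin{theorem}\label{main}
Let the conductances on $L_n$ be positive and doubly periodic, and let $r>0$. Let $\xi\in\T$ and $\ell=n\min_a\xi_a$. For all distinct edges $e_1,\dots,e_k$ of $\T_n$ within distance $r$ of $n\xi$,
$$
\bigl|\PP_n(e_1,\dots,e_k)-\mu_{B(\xi)}(e_1,\dots,e_k)\bigr|\le C\,\ell^{-1/4},
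$$
where $C$ depends only on $r$ and the spectral curve. For $\xi$ in a compact subset of a region $\T_E$, the difference is exponentially small in $n$.
\end{theorem}

Because $C$ depends on the conductances only through the spectral curve, the theorem covers two natural settings. One may use the same conductances for every $n$, and then the grove seen from $n\xi$ converges locally to $\mu_{B(\xi)}$. One may also fix the conductances on $L_1$ and evolve them by \eqref{yd}, as in \cite{G17}. Then $\mu_{B(\xi)}$ is the EGM for the conductances on $L_n$, which need not be periodic in $n$. The arctic curve is the same in both settings.

The proof occupies the next three subsections.

\subsection{Contours}
Call $\xi\in\T$ \emph{generic} if the zeros of $dF_\xi$ are simple, and $\im F_\xi$ takes different values at any two zeros in the closure of $\Sigma^+$ that do not lie on the same $\partial E$.

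Generic points are dense. Indeed, multiple zeros occur only on the arctic curve and at $\Phi(o_+)$. Elsewhere two such zeros $\zeta,\zeta'$ depend smoothly on $\xi\in\R^3_{>0}$. The homogeneous function $\im F_\xi(\zeta)-\im F_\xi(\zeta')$ has gradient $(\im F_a(\zeta)-\im F_a(\zeta'))_a$. If this gradient vanished, then \eqref{logs} and (H4) would make $R$ affine on the segment from $\Log\zeta$ to $\Log\zeta'$. That segment would then lie in the closure of a single $E$, which we have excluded.

Fix a generic $\xi$, and put $F=nF_\xi$, $u=\re F$ and $B=B(\xi)$. We construct four disjoint \emph{arms} from $B$ to infinity in $\R^2$, alternately ascending and descending in cyclic order. We identify $\Sigma^+$ with the interior of $\A$.

In case (L), the arms are the four gradient lines of $u$ that issue from $\zeta$.

In case (E), list the local maxima and minima of $u$ along $\partial E$. Count an end of $\partial E$ as a maximum or a minimum according as $u\to+\infty$ or $u\to-\infty$. The list alternates and has four or five terms, and we take four consecutive ones. For an end, the arm is the ray from $B$ in $E$ parallel to the adjacent tentacle. For a zero of $dF$, the arm is the segment from $B$ to that zero, followed by the gradient line that leaves it into $\Sigma^+$. This gradient line ascends from a maximum and descends from a minimum, and we label the rays by the same rule.

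Along these gradient lines $\im F$ is constant. By genericity they meet no further zero of $dF$, except possibly on $\partial E$. That is impossible too: each maximum on $\partial E$ is adjacent to, and hence higher than, each minimum on $\partial E$. The real locus is a union of gradient lines, so they do not meet it again. Therefore ascending arms go to infinity in the direction of some $A_a$, and descending arms in the direction of some $\sigma A_a$.

The four ends alternate at infinity. So the two descending arms have different directions, say $\sigma A_{a+1}$ and $\sigma A_{a-1}$, and they bound a region $X$ containing the direction $A_a$. Likewise the ascending arms have directions $A_{b\pm1}$, and they bound a region $X'$ containing the direction $\sigma A_b$. The ascending arm in $X$ has direction $A_a$, and the descending arm in $X'$ has direction $\sigma A_b$. In particular $a\ne b$. Put $\Gamma=\widehat{\partial X}$ and $\Gamma'=\widehat{\partial X'}$.

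\begin{lemma}\label{deform}
With these $a$ and $b$, and with the inner integrals taken in $q$,
$$
M_{ab}(e,f)=\epsilon_{ab}K_B(e,f)+\frac1{(2\pi i)^2}\int_\Gamma\int_{\Gamma'}W_{ef},
$$
$$
M_{aa}(e,f)=\frac1{(2\pi i)^2}\int_\Gamma\int_{\sigma\Gamma}W_{ef},\qquad
M_{bb}(e,f)=\frac1{(2\pi i)^2}\int_{\sigma\Gamma'}\int_{\Gamma'}W_{ef}.
$$
\end{lemma}

\begin{proof}
Let $\Xi_b$ be as in the proof of Theorem \ref{exact}. The only poles of $\eta_f$ lie on the sets $\sigma A_j$. So for $p\notin\Gamma'$ the residue theorem gives
\begin{equation}\label{cauchy}
\frac1{2\pi i}\int_{\Gamma'}\Omega(p,q)\eta_f(q)=\Xi_b(p)-1_{X'}(\Log p)\,\eta_f(p).
\end{equation}
Choose a simple path $\gamma$ in the sector $X\cap X'$ that runs from $B$ to infinity and eventually stays in $E_{ab}$. In $\partial X$, replace the arm that lies in $X'$ by $\gamma$. The lift of the new curve encloses $A_a$ and no other pole of $\psi_e\Xi_b$, so it computes $\Res_{A_a}\psi_e\Xi_b$.

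Over the sector between $\gamma$ and the old arm, $\psi_e(\Xi_b-\eta_f)$ is holomorphic, including at the points of $\sigma A_b$. Also $\partial X$ runs from $\sigma A_{a+1}$ to $\sigma A_{a-1}$, so $\gamma$ is traversed towards $B$ exactly when $b=a+1$. Hence
$$
\Res_{A_a}\psi_e\Xi_b=\frac1{2\pi i}\int_\Gamma\psi_e\,(\Xi_b-1_{X'}\eta_f)-\frac{\epsilon_{ab}}{2\pi i}\int_{\hat\gamma}\psi_e\eta_f .
$$
By Lemma \ref{green} the last term, with its sign, equals $\epsilon_{ab}(K_B-K_{E_{ab}})(e,f)$. Theorem \ref{exact} and \eqref{cauchy} now give the first formula.

By genericity, $\partial X$ and $-\partial X$ are disjoint. The ends of $\partial X$ lie outside $-X$, so all of $\partial X$ does. The analogue of \eqref{cauchy} for $-X$ and $\Xi_a$ therefore has no second term on $\Gamma$. This gives the formula for $M_{aa}$, and the one for $M_{bb}$ is proved in the same way.
\end{proof}

\subsection{An estimate along gradient lines}
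The zeros of $dF$ may be arbitrarily close to each other and to the poles. The following estimate does not depend on their positions.

\begin{lemma}\label{estimate}
Let $\ell$ be larger than a suitable constant, and let $e,f$ be within distance $r$ of $n\xi$.
\begin{enumerate}
\item If $p,p'$ lie on the closure of one gradient line of $u$ in $\Sigma^\circ$, and $u(p)\le u(p')$, then
$$U_e(p)\le U_e(p')-\tfrac12(u(p')-u(p))+O(1).$$
\item Let $\gamma$ be a gradient line descending from a zero $p_0$ of $dF$ to a pole, and let $\gamma'$ be one ascending from a zero $q_0$ to a pole. If they are disjoint except possibly at their starting points, then
$$\Bigl|\int_\gamma\int_{\gamma'}W_{ef}\Bigr|\lesssim\ell^{-1/4}\exp(U_e(p_0)-U_f(q_0)).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta_j$ be the zeros of $dF$. Put
$$\nu(p)=\min_j\bar d(p,\zeta_j),\qquad s(t)=\min\bigl(1,\min_j|t-u(\zeta_j)|\bigr),\qquad s(p)=s(u(p)).$$
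Our norm is comparable to a smooth norm on the canonical bundle twisted by the points at infinity. So, as in Lemma \ref{bounds}, $|dF(p)|$ is comparable to a scalar times $\prod_jd_0(p,\zeta_j)$. By \eqref{metric},
\begin{equation}\label{doubling}
|dF(q)|\lesssim|dF(p)|\qquad\text{if }d(p,q)\le\nu(p).
\end{equation}

Let $\alpha$ be the point at infinity nearest to $p$. By \eqref{metric} again, $d_0(p,\zeta_j)\gtrsim\bar d(p,\zeta_j)\,d_0(\alpha,\zeta_j)$. The residue of $dF$ at $\alpha$ has modulus at least $\ell/m$, so $|dF(p)|\gtrsim\ell\prod_j\bar d(p,\zeta_j)$.

By Lemma \ref{zeros}, for $\xi$ in the closed triangle the section $dF_\xi$ has no zero of order more than three. By compactness, balls of some fixed radius contain at most three of the $\zeta_j$. Hence $|dF|\gtrsim\ell\nu^3$.

Next, $s\lesssim\nu|dF|$. If $\nu<1$ this follows by integrating \eqref{doubling} up to the nearest zero, and if $\nu=1$ it follows from the bound just proved. Therefore $|dF|^4\gtrsim\ell\,(\nu|dF|)^3\gtrsim\ell s^3$, that is,
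\begin{equation}\label{lower}
|dF|\gtrsim\ell^{1/4}s^{3/4}.
\end{equation}

Parametrize a gradient line by $t=u$. Its length element is
$$|dp|=dt/|dF|\lesssim\ell^{-1/4}s(t)^{-3/4}\,dt.$$
The number of zeros is bounded, so the part between $p$ and $p'$ has length $\lesssim\ell^{-1/4}(1+u(p')-u(p))$. The function $U_e-u$ is a combination of the $u_\alpha$ with bounded coefficients, so it has a bounded Lipschitz constant. This proves (1).

For (2), put $\delta=s/|dF|$, so that $\delta\lesssim\nu$. By \eqref{doubling} and Cauchy's estimates, there is a small constant $\kappa>0$ with the following property. Each $p$ with $s(p)>0$ has a neighbourhood $N_p$ that a local primitive $F$ maps conformally onto the disc of radius $\kappa s(p)$ about $F(p)$. This neighbourhood is comparable to a ball of radius $\delta(p)$, and on it $|dF|\asymp|dF(p)|$ and $\delta\asymp\delta(p)$. We split the inner integral according to whether $q\in N_p$.

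If $q\notin N_p$, then $\bar d(p,q)\gtrsim\delta(p)$. Also $\bar d(p,q)\gtrsim\delta(q)$, because either $p\notin N_q$ or $\delta(q)\asymp\delta(p)$. By Lemma \ref{bounds},
$$|W_{ef}(p,q)|\lesssim\exp(U_e(p)-U_f(q))\,\delta(p)^{-1/2}\delta(q)^{-1/2}.$$
By (1) and \eqref{lower}, on $\gamma$ we have
\begin{equation}\label{dom}
\exp(U_e(p)-U_e(p_0))\,\delta(p)^{-1/2}|dp|\lesssim\ell^{-1/8}\exp\bigl(-\tfrac12|t-u(p_0)|\bigr)\,s(t)^{-7/8}\,dt .
\end{equation}
The integral of the right side is $O(\ell^{-1/8})$, and the same holds on $\gamma'$. So this part satisfies the required bound.

It remains to treat $q\in N_p$. Along $\gamma'$ the function $\im F$ is constant and $u$ is monotone. So $F$ maps $\gamma'\cap N_p$, if it is nonempty, onto a single horizontal chord of the disc, which misses the centre. By Cauchy's theorem we may replace the chord by the shorter arc of the circle. This arc has length $\lesssim\delta(p)$ and distance $\gtrsim\delta(p)$ from $p$, and $U_f$ varies by $O(1)$ on $N_p$. By (1), the integral over $\gamma'\cap N_p$ is thus $O(\exp(U_e(p)-U_f(q_0)))$. Finally, $\int_\gamma\exp(U_e)\,|dp|\lesssim\ell^{-1/4}\exp(U_e(p_0))$ by (1) and \eqref{lower}.
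\end{proof}

\subsection{Proof of Theorem \ref{main}}
We may assume that $\ell$ is large, since otherwise the bound is trivial. By continuity we may also assume that $\xi$ is generic.

Choose a base point $p_*$ as follows. In case (L) let $p_*=\zeta$. If $\partial E$ is an oval, let $p_*$ be the lower of its two maxima. If $\partial E$ is an arc, let $p_*$ be its middle zero when there are three, and either zero when there are two. In all cases $K_B=K_{\Log p_*}$.

Let $p_0$ and $q_0$ be the zeros at which a descending and an ascending gradient line of the arms start. Then
$$U_e(p_0)\le U_e(p_*)+O(1),\qquad U_e(q_0)\ge U_e(p_*)-O(1).$$
On an arc this is Lemma \ref{estimate}(1), applied along the arc. On an oval it holds because $u(p_0)\le u(p_*)\le u(q_0)$ and $U_e-u$ is bounded there.

Put $\lambda_e=\exp U_e(p_*)$, and recall that $U_e\circ\sigma=-U_e$. Lemmas \ref{deform} and \ref{estimate} show that the three quantities
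$$
\frac{M_{aa}(e,f)}{\lambda_e\lambda_f},\qquad \lambda_e\lambda_fM_{bb}(e,f),\qquad \frac{\lambda_f}{\lambda_e}\bigl(M_{ab}(e,f)-\epsilon_{ab}K_B(e,f)\bigr)
$$
are $O(\ell^{-1/4})$. Lemma \ref{bounds} shows that $(\lambda_f/\lambda_e)K_B(e,f)=O(1)$.

In the Pfaffian of Proposition \ref{pf}, divide the row and column indexed by $(e_i,a)$ by $\lambda_{e_i}$, and multiply those indexed by $(e_i,b)$ by $\lambda_{e_i}$. The Pfaffian is unchanged. Its entries are now bounded, and its $aa$ and $bb$ entries are $O(\ell^{-1/4})$. Therefore
$$\PP_n(e_1,\dots,e_k)=\det\bigl(K_B(e_i,e_j)\bigr)+O(\ell^{-1/4}).$$

If $\xi$ stays in a compact subset of $\T_E$, the zeros stay in a compact subset of $\Sigma^\circ$, and $u(q_0)-u(p_0)\ge\varepsilon n$ for some fixed $\varepsilon>0$. Take instead for all $\log\lambda_e$ the value of $u$ halfway between the highest minimum and the lowest maximum on $\partial E$. The three quantities are then exponentially small in $n$. \qed

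\subsection{Uniform groves}
Let the conductances be constant. Then $\Sigma$ is the sphere, $\Sigma^+$ is the unit disc, $\sigma p=-p$, and $A_a=\{\alpha_a\}$ with $\alpha_a=\exp(2\pi ia/3)$. We have
$$
\psi_v=\prod_a\Bigl(\frac{\alpha_a+p}{\alpha_a-p}\Bigr)^{v_a},\qquad\Omega=\frac{p+q}{p-q}\,\frac{dp}{2p},\qquad dF_\xi=2\,\frac{Zp^4+p^2+\bar Z}{1-p^6}\,dp,
$$
where $Z=\sum_a\xi_a\alpha_a$. Case (L) holds exactly when $|Z|<\frac12$, which is the inscribed circle of \cite{PS05}. At the centre of the triangle $\zeta=o_+$, and the local limit is the uniform spanning tree.

\subsection{Cusps}
For generic conductances with $m\ge2$, the numbers $t_1,\dots,t_m$ are distinct, so $\A$ has parallel tentacles.

\begin{proposition}\label{sharp}
Suppose that some $A_a$ has more than one point, and use the same conductances for every $n$. Then there are $\xi_0\in\T$ and edges $e_n$ at bounded distance from $n\xi_0$ such that $n^{1/4}\,|\PP_n(e_n)-\mu_{B(\xi_0)}(e_n)|$ tends to a nonzero limit.
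\end{proposition}

\begin{proof}
Say $a=1$, and let $\partial E$ be the arc between consecutive points $\alpha,\alpha'$ of $A_1$. For $p\in\partial E$, the differential $dF_{\Phi(p)}$ has three zeros $p,p,p'$ on $\partial E$. As $p\to\alpha$, every limit $\xi$ of $\Phi(p)$ has $\xi_1=0$. By Lemma \ref{zeros} the limiting section of the twisted canonical bundle vanishes to order at most two at $\alpha$, so $p'$ stays away from $\alpha$. The same holds at $\alpha'$. Hence $p'=p$ at some point $\zeta\in\partial E$.

Put $\xi_0=\Phi(\zeta)$. Since $\re F_{\xi_0}\to+\infty$ at both ends of the arc, there is a real coordinate $x$ at $\zeta$ with $F_{\xi_0}=F_{\xi_0}(\zeta)+x^4$.

Take the edges $e=e_n$ parallel to $\e_2-\e_3$ and in one class modulo the periods. By Proposition \ref{bloch}(3), $\psi_e\eta_e$ does not depend on $n$. It does not vanish at $\zeta$. Indeed, by Step 1 of that proposition, the ratio $\psi_{e^+}/\psi_{e^-}$ is negative at $\zeta$ and at $\sigma\zeta$.

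The proof of Theorem \ref{phases} shows that $\xi_0$ is in the closure of $\T_E$. Choose generic $\xi_n\in\T_E$ with $n|\xi_n-\xi_0|\to0$, and use their contours. By Lemma \ref{deform}, the difference in question is $\pm(2\pi)^{-2}\int_\Gamma\int_{\Gamma'}W_{ee}$. Near $(\zeta,\zeta)$ write
$$W_{ee}=\exp(F(p)-F(q))\,H_n(x,x')\,\frac{dx\,dx'}{x-x'}.$$
By Lemma \ref{bounds} the $H_n$ are holomorphic and uniformly bounded, and $H_n(0,0)\,dx=(\psi_e\eta_e)(\zeta)$.

In the variable $y=n^{1/4}x$ we have $F-F(\zeta)\to y^4$ locally uniformly. So $\Gamma'$ tends to the imaginary axis, and $\Gamma$ tends to the four rays on which $y^4<0$, oriented alternately inwards and outwards. A critical value separates the values of $u$ on $\Gamma$ from those on $\Gamma'$, so $N_p$ never meets $\Gamma'$. Thus \eqref{dom} makes the rescaled integrands uniformly integrable, and
$$
n^{1/4}\int_\Gamma\int_{\Gamma'}W_{ee}\to\pm H_n(0,0)\,J,\qquad J=\iint\frac{\exp(y^4-y'^4)}{y-y'}\,dy'\,dy .
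$$
Multiplying the exponent by $\lambda>0$ multiplies $J$ by $\lambda^{-1/4}$. Differentiating at $\lambda=1$ gives
$$J=-4\iint(y^3+y^2y'+yy'^2+y'^3)\exp(y^4-y'^4)\,dy'\,dy.$$
Over the four rays, $\int y^j\exp(y^4)\,dy$ is nonzero exactly when $j\equiv1\pmod4$. Hence
$$J=-4\int y\exp(y^4)\,dy\int y'^2\exp(-y'^4)\,dy'\ne0.\qedhere$$
\end{proof}

\section{Further questions}
\begin{itemize}
\item We have treated only the triangular lattice. Is there an analogue of the domains of \cite{BBG26} for groves on other periodic networks?
\item When the conductances are periodic under \eqref{yd}, is the curve of Theorem \ref{phases}(3) always a component of the curve $\tilde Q=0$ of \cite{G17}? For a $1\times2$ fundamental domain with eight tentacles, our degree is $5$ if $g=2$ and $3$ if $g=0$. These are the degrees in his examples.
\item Theorem \ref{exact} should give access to the fluctuations at the arctic curve and in the liquid region. What are they near $\Phi(o_+)$, where the covering $\A\to\A/\pm$ is branched?
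\end{itemize}

\end{document}
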